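\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{ques}{Question}[section]

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\e{\epsilon}
\def\I{{\mathcal I}}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up for the Broadwell Model]{Finite Time Blow-up for the
Broadwell Model of the Boltzmann Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that nonnegative solutions of the Broadwell model
\[
\partial_tf_v+v\cdot\nabla f_v=\sum_{i=1}^nf_{e_i}f_{-e_i}-nf_vf_{-v},
\qquad v\in\{\pm e_1,\dots,\pm e_n\},
\]
can blow up in finite time in every space dimension $n\ge3$. This
includes Broadwell's six velocity gas in $\R^3$. The initial data are
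compactly supported and of class $C^\beta$ for any given
$\beta<n-2$. The solution becomes unbounded at one point, at the scale
invariant rate. Consequently smooth solutions admit no a priori
pointwise bound in terms of the size of their data.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This paper concerns the growth of solutions $f=(f_v)_{v\in V}$,
$V=\{\pm e_1,\dots,\pm e_n\}\subset\R^n$, of the Broadwell system
\begin{equation}\label{1.1}
D_vf_v:=\partial_tf_v+v\cdot\nabla f_v
=\sum_{i=1}^nf_{e_i}f_{-e_i}-nf_vf_{-v},\qquad x\in\R^n,\ t>0,
\end{equation}
with bounded continuous initial data
\begin{equation}\label{1.2}
f_v(x,0)=f^0_v(x)\ge0 .
\end{equation}
By a solution we mean a continuous function which is bounded on
compact time intervals and satisfies \eqref{1.1} in integrated form
along the characteristics. Problem \eqref{1.1},\eqref{1.2} has a unique
solution on a maximal time interval $[0,T^*)$. This solution is
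nonnegative, and it is classical if $f^0\in C^1$ (see Appendix
\ref{secA}). We write $\|f(t)\|_\infty=\sup_{v,x}|f_v(x,t)|$.

For $n=3$, \eqref{1.1} is the six velocity model introduced by
Broadwell \cite{Br}, the basic example of a discrete Boltzmann equation
\cite{G,PI}. Here $f_v$ is the density of particles with velocity $v$,
and a head-on collision sends a pair of particles off along another
coordinate axis. Mass, momentum and energy are conserved, and
Boltzmann's $H$-theorem holds.

For solutions depending on one space variable the theory is well
developed. After the work of Nishida and Mimura \cite{NM} and Tartar
\cite{Ta}, global bounded solutions with large data were obtained for
general classes of discrete models by Beale \cite{Be} and Bony
\cite{Bo1}. In several space variables global existence is known for
small data and near equilibrium (see, e.g., \cite{I1,K,Bo2}).

For large data in several variables it has been a long-standing open
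problem whether solutions stay bounded on finite time intervals; see
the survey \cite{PI}. Illner \cite{I2} gave examples in which the
solution becomes much larger than its data, but not in which it blows
up in finite time. Blow-up does occur when the loss term is deleted
\cite{ACI}. The closest earlier work is that of Bressan and Fonte
\cite{BF} on the case $n=2$. They ruled out self-similar blow-up,
derived restrictions on the blow-up rate, and discussed a possible
blow-up scenario. We know of no earlier example of finite time blow-up
for \eqref{1.1},\eqref{1.2} in any dimension.

We address the following question.

\begin{ques}\label{ques1}
Is $T^*=\infty$ for all data \eqref{1.2}? Is there at least a function
$\varphi$ such that all solutions with data $f^0\in C_c^\infty$ satisfy
\begin{equation}\label{1.3}
\|f(t)\|_\infty\le\varphi(T,A)\qquad\text{whenever }
\|f^0\|_\infty\le A\text{ and }0\le t<\min\{T,T^*\}\,?
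\end{equation}
\end{ques}

\begin{rem}\label{rem1}
If $f$ solves \eqref{1.1} then so does $\lambda f(\lambda x,\lambda t)$
for $\lambda>0$. The rate $(T^*-t)^{-1}$ is invariant under this
scaling, and by Theorem \ref{thmA} no solution blows up more slowly.
\end{rem}

Our main result answers the first part of Question \ref{ques1} in the
negative when $n\ge3$. For noninteger $\beta>0$, $C^\beta$ denotes the
usual H\"older space of order $\beta$.

\begin{thm}\label{thm1.1}
Suppose $n\ge3$, $T>0$, and $\beta\in(0,n-2)$ is not an integer. Then
there exist nonnegative, compactly supported data
$f^0\in C^\beta(\R^n)$, which are $C^\infty$ outside finitely many
hyperplanes, such that the solution of \eqref{1.1},\eqref{1.2} has
$T^*=T$. Moreover, for some constant $C$,
\begin{equation}\label{1.4}
f_v(x,t)\le\frac{C}{T-t+|x|}\qquad\text{for }v\in V,\ x\in\R^n,\ 0\le t<T,
\end{equation}
and
\begin{equation}\label{1.5}
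\limsup_{(x,t)\to(0,T^-)}\,(T-t+|x|)\max_{v\in V}f_v(x,t)>0 .
\end{equation}
\end{thm}

Thus for $n=3$ blow-up occurs for H\"older continuous data of every
exponent less than one, and for $n\ge4$ it occurs for classical
solutions. The next theorem shows that \eqref{1.3} fails as well.

\begin{thm}\label{thm1.2}
Let $n$, $T$, and $\beta$ be as in Theorem \ref{thm1.1}. Then there is
a sequence of nonnegative $C^\infty$ data, bounded in $C^\beta(\R^n)$
and supported in a fixed ball, whose solutions $f^{(l)}$ and existence
times $T_l^*$ satisfy
\[
\sup\{\|f^{(l)}(t)\|_\infty:0\le t<\min\{T,T^*_l\}\}\to\infty
\quad\text{as }l\to\infty .
\]
\end{thm}

\begin{rem}\label{rem2}
The data in Theorem \ref{thm1.1} consist of two opposite beams; the
other $2n-2$ components vanish initially. The data for different $T$
are rescalings of each other. Their $L^p$ norm is a constant times
$T^{n/p-1}$ and their support has diameter $O(T)$. Hence blow-up occurs
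with arbitrarily small mass, and also in a periodic box.
\end{rem}

\begin{rem}\label{rem3}
We do not decide whether blow-up can occur for $C^\infty$ data, for
Lipschitz data when $n=3$, or for any data when $n=2$.
\end{rem}

Our construction resembles one in Taliaferro's work \cite{T}
on parabolic Choquard-Pekar inequalities. His large solutions solve the
free linear equation except on a sequence of pairwise disjoint sets
which shrink to a point. Each of these sets carries a peak whose height
and shape are chosen in advance. The nonlinear term then has to be
examined on only one set at a time, where the matter reduces by scaling
to a strict inequality between exponents. We do the same with free
transport in place of the heat equation, and our inequality is
$\beta<n-2$. Since \eqref{1.1} is an equation, however, a peak cannot
be inserted by hand. It has to be produced by the earlier ones. The
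idea of letting each scale amplify a finer one which is already present
in H\"older continuous data is familiar from the work of C\'ordoba,
Mart\'inez-Zoroa and Zheng \cite{CMZ} on the Euler equations; see also
the cascade in \cite{Tao}. No result of these papers is used in our
proofs.

The mechanism for $n=3$ is as follows. Let two thin slabs of particles,
with velocities $\pm e_1$ and normals $(\pm1,1,1)$, pass through each
other. A particle with velocity $e_2$ can travel along their
intersection for a long time, whereas particles with velocity $\pm e_1$
or $-e_2$ cross it quickly. So $f_{e_2}$ becomes much larger than
$f_{\pm e_1}$, while the loss terms remain negligible. The outgoing
particles form a new slab, as thin as the thinner of the two incoming
ones, and the process is repeated along the next axis. Our data contain
slabs of thickness about $q^j$ and height $q^{\beta j}$ for all
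$j\ge0$, where $q$ is small. The $j$th slab is amplified in $j$
successive peaks and is then used to amplify all the thinner ones.

In Section \ref{sec2} we define the sets on which collisions take place
and collect their properties. In Section \ref{sec3} we construct a
single peak. In Section \ref{sec4} we join the peaks and prove Theorems
\ref{thm1.1} and \ref{thm1.2}. Appendix \ref{secA} recalls the local
theory.

\section{Preliminary Lemmas}\label{sec2}

From now on $n\ge3$ and $\beta\in(0,n-2)$ are fixed, and we place the
blow-up at the origin of space-time. Fix
$\chi\in C_c^\infty((-\frac1{10},\frac1{10}))$ with $0\le\chi\le1$ and
$\chi(0)=1$. The constants $C$, and those implied by $O(\cdot)$, depend
only on $n$, $\beta$, and $\chi$. The number $q>0$ is small in terms of
the same quantities, and
\[
\theta:=q+q^{n-2-\beta}.
\]

Indices of coordinates are read modulo $n$. Thus $e_j$, $x_j$, and the
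components $\eta_j$ of $\eta\in\Sigma:=\{-1,1\}^n$ are defined for all
$j\in\Z$. Let $\sigma_j\eta$ be $\eta$ with its $j$th sign reversed,
and let $\sigma_S=\prod_{j\in S}\sigma_j$. The functions
\[
\psi_\eta(x,t)=\eta\cdot x-t,\qquad\eta\in\Sigma,
\]
satisfy
\begin{equation}\label{2.1}
D_v\psi_\eta=0\ \text{ if }\eta\cdot v=1,\qquad
D_v\psi_\eta=-2\ \text{ if }\eta\cdot v=-1 .
\end{equation}

For $j\in\Z$ define
\[
g_j^+(s)=q^{\beta j}\chi\Bigl(\frac{s-q^j}{q^{j+1}}\Bigr),\qquad
g_j^-(s)=g_j^+(s-q^{j+1})+g_j^+(s+q^{j+1}).
\]
Then
\begin{equation}\label{2.2}
0\le g_j^\pm\le q^{\beta j},\qquad|(g_j^\pm)'|\le Cq^{\beta j-j-1},
\qquad\supp g_j^\pm\subset\{|s-q^j|\le2q^{j+1}\},
\end{equation}
and
\begin{equation}\label{2.3}
\operatorname{dist}(\supp g_j^+,\supp g_j^-)\ge q^{j+1}/2 .
\end{equation}
Writing $g_j^{\pm1}=g_j^\pm$, we set
\[
\gamma_j^\eta=g_j^{\eta_{j+1}}(\psi_\eta),\qquad
\Gamma_m^\eta=\sum_{j\ge m}\gamma_j^\eta .
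\]
The function $\Gamma_m^\eta$ is continuous, is at most $q^{\beta m}$,
and is supported where $0\le\psi_\eta\le2q^m$.

There will be one peak for each pair $(m,\e)$ with $m\ge0$ and
$\e\in\Sigma$. When such a pair is given we write
\[
k=m-n+1,\qquad J=\{k,\dots,m\},\qquad\e'=\sigma_m\e,\qquad
v_j^\pm=\pm\e_je_j\quad(j\in J),
\]
and we use on $\R^{n+1}$ the linear coordinates
\[
\nu=\psi_\e,\qquad h_j=-2\e_jx_j\quad(j\in J).
\]
In these coordinates
\begin{equation}\label{2.4}
\psi_{\sigma_S\e}=\nu+\sum_{j\in S}h_j\quad(S\subset J),\qquad
-t=\nu+\frac12\sum_{j\in J}h_j ,
\end{equation}
and
\begin{equation}\label{2.5}
D_{v_j^+}=-2\partial_{h_j},\qquad
D_{v_j^-}=2\partial_{h_j}-2\partial_\nu .
\end{equation}
Let $a_\emptyset=\Gamma_{m+1}^\e$, and let
$a_S=\gamma_{\min S}^{\sigma_S\e}$ for nonempty $S\subset J$. Define
\[
M_j^+=\prod_{S\not\ni j}a_S,\qquad M_j^-=\prod_{S\ni j}a_S,\qquad
M=\prod_{S\subset J}a_S,\qquad\Omega_m^\e=\supp M .
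\]
We write $M_j^\pm[m,\e]$, and so on, when the pair has to be shown. By
\eqref{2.1},
\begin{equation}\label{2.6}
D_{v_j^\pm}M_j^\pm=0\quad\text{and}\quad M_j^+M_j^-=M
\qquad\text{for every }j\in J .
\end{equation}
In other words, $(M_j^\pm)$ is a freely moving local equilibrium of
\eqref{1.1}.

The beams which enter the peaks have the profiles
\[
N_m^\e=\Gamma_m^\e H_m^\e,\qquad\text{where}\quad
H_m^\e=\prod_{\emptyset\ne S\subset J\setminus\{m\}}a_S .
\]
The function $N_m^\e$ depends only on the $n$ coordinates
\[
y_m^\e:=(h_k,\dots,h_{m-1},\nu),
\]
which are constant along characteristics with velocity $\e_me_m$. Note
that
\[
y_m^{\e'}=(h_k,\dots,h_{m-1},\nu+h_m),\qquad
y_{m+1}^\e=(h_{k+1},\dots,h_m,\nu),\qquad v_k^+=\e_{m+1}e_{m+1}.
\]

The first lemma says that the beam leaving one peak is divided between
two peaks of the next generation.

\begin{lem}\label{lem2.1}
We have
\begin{equation}\label{2.7}
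M_k^+[m,\e]=N_{m+1}^\e,\qquad N_m^\e=M_m^+[m,\e]+M_m^-[m,\e'],
\end{equation}
and
\begin{equation}\label{2.8}
M_m^+[m,\e]\,M_m^+[m,\e']=0=M_m^-[m,\e]\,M_m^-[m,\e'].
\end{equation}
\end{lem}

\begin{proof}
The first identity is the definition of $N_{m+1}^\e$. The second
follows from $\Gamma_m^\e=\Gamma_{m+1}^\e+\gamma_m^\e$ and
\begin{equation}\label{2.9}
M_m^+[m,\e]=\Gamma_{m+1}^\e H_m^\e,\qquad
M_m^-[m,\e']=\gamma_m^\e H_m^\e .
\end{equation}
The functions $H_m^\e$ and $H_m^{\e'}$ contain the factors
$g_{m-1}^{\e_m}(\psi_\e+h_{m-1})$ and
$g_{m-1}^{-\e_m}(\psi_{\e'}+h_{m-1})$ respectively. By \eqref{2.3},
$H_m^\e H_m^{\e'}=0$ where $|\psi_\e-\psi_{\e'}|<q^m/2$. On the
supports of $\Gamma_{m+1}^\e\Gamma_{m+1}^{\e'}$ and of
$\gamma_m^\e\gamma_m^{\e'}$ we have $|\psi_\e-\psi_{\e'}|\le4q^{m+1}$.
This proves \eqref{2.8}.
\end{proof}

Define the boxes
\begin{gather*}
R_m=\prod_{j=k}^{m-1}[q^j-4q^{j+1},\,q^j+4q^{j+1}],\qquad
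Z_m=R_m\times[0,2q^m],\\
Z_m^+=R_m\times[0,2q^{m+1}],\qquad
Z_m^-=R_m\times[q^m-2q^{m+1},\,q^m+2q^{m+1}].
\end{gather*}
Both $Z_m^+$ and $Z_m^-$ lie in $Z_m$.

\begin{lem}\label{lem2.2}
\begin{enumerate}[(i)]
\item We have $y_m^\e\in Z_m$ on $\supp N_m^\e$, $y_m^\e\in Z_m^+$ on
$\supp M_m^+$, and $y_m^{\e'}\in Z_m^-$ on $\supp M_m^-$.
\item On $\Omega_m^\e$ we have $0\le\nu\le2q^{m+1}$ and
$|h_j-q^j|\le4q^{j+1}$ for $j\in J$. Moreover
\begin{equation}\label{2.10}
\Bigl|h_j-q^j+\frac{1-\e_{j+1}}2\,q^{j+1}\Bigr|\le\frac{q^{j+1}}5
\qquad\text{for }k\le j<m .
\end{equation}
\item On $\Omega_m^\e$ we have $q^k/4<-t<q^k$ and $|x|<q^k$. The sets
$\Omega_m^\e$ are pairwise disjoint.
\end{enumerate}
\end{lem}

\begin{proof}
On $\supp N_m^\e$ we have $0\le\nu\le2q^m$, and the factors $a_{\{j\}}$
give $|\nu+h_j-q^j|\le2q^{j+1}$ for $k\le j<m$. Since
$\nu\le2q^{j+1}$, we get $y_m^\e\in Z_m$. The rest of (i) follows from
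\eqref{2.9}. The first two estimates in (ii) are obtained in the same
way.

Let $k\le j<m$. If $\e_{j+1}=1$ then $a_{\{j\}}=g_j^+(\nu+h_j)$. If
$\e_{j+1}=-1$ then $a_{\{j,j+1\}}=g_j^+(\nu+h_j+h_{j+1})$. On
$\Omega_m^\e$ the argument of this factor is within $q^{j+1}/10$ of
$q^j$, while $\nu=O(q^{j+2})$ and $h_{j+1}=q^{j+1}+O(q^{j+2})$. This
gives \eqref{2.10}.

The bounds in (iii) follow from (ii) and \eqref{2.4}. Sets with
different $m$ lie in disjoint time intervals, and sets with the same
$m$ lie in different orthants.
\end{proof}

By an \emph{$i$-plane} we mean a two dimensional plane in $\R^{n+1}$ on
which all space coordinates except $x_i$ are constant. It contains the
characteristics with velocities $\pm e_i$ through each of its points.
The next lemma is what prevents unwanted collisions.

\begin{lem}\label{lem2.3}
Every $i$-plane $\Pi$ has one of the following two properties.
\begin{enumerate}[(a)]
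\item $\Pi$ meets at most one of the sets $\Omega_l^\eta$, and all
functions $N_l^\eta$ with $l\equiv i\pmod n$ vanish on $\Pi$.
\item There is a pair $(m,\e)$ with $m\ge0$ and $m\equiv i\pmod n$ such
that $\Pi$ meets none of the sets $\Omega_l^\eta$ except possibly
\[
\Omega_m^\e,\quad\Omega_m^{\e'},\qquad\text{and, if $m\ge1$,}\qquad
\Omega_{m-1}^\e,\quad\Omega_{m-1}^{\e'},
\]
and all functions $N_l^\eta$ with $l\equiv i\pmod n$, except possibly
$N_m^\e$ and $N_m^{\e'}$, vanish on $\Pi$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $\Pi$ meets $\Omega_m^\e$. Let $j$ be the element of $J$
congruent to $i$, and let $E=J\setminus\{j\}$. By Lemma
\ref{lem2.2}(ii), for each $l\in E$ the constant value of $-2\e_lx_l$
on $\Pi$ lies in $[q^l/2,2q^l]$. These intervals are pairwise disjoint.
Hence $\Pi$ determines the set of integers $E$ and the signs $\e_l$,
$l\in E$. By Lemma \ref{lem2.2}(i) the same is true, with $j=m$, if
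$m\equiv i$ and $N_m^\e$ does not vanish on $\Pi$.

If $\Pi$ determines no such set $E$, then (a) holds. If $E$ does not
consist of consecutive integers, then $k<j<m$ and $m=\max E$. In this
case \eqref{2.10}, applied to $h_{j-1}$, shows that $\Pi$ also
determines $\e_j$. So (a) holds again. Finally, if
$E=\{l-n+1,\dots,l-1\}$ for some $l$, then $(m,j)$ is $(l,l)$ or
$(l-1,l-n)$, and only the $i$th sign of $\e$ is undetermined. This
gives (b).
\end{proof}

We now fix the heights of the peaks. With the convention
$\min\emptyset=m+1$, put
\[
A_j^+=\prod_{S\not\ni j}q^{\beta\min S},\qquad
A_j^-=\prod_{S\ni j}q^{\beta\min S},\qquad b_m=A_m^- ,
\]
where $S$ runs over subsets of $J$. Then $M_j^\pm\le A_j^\pm$, and
\begin{equation}\label{2.23}
A_m^+=q^\beta b_m,\qquad A_k^+=b_{m+1},\qquad
A_j^+A_j^-=q^\beta b_m^2\quad(j\in J).
\end{equation}
Let
\begin{equation}\label{2.24}
K=\frac12\int_\R\chi^{2^{n-1}}ds,\qquad
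\rho_m=K^{-1}q^{n-3-\beta-m},\qquad c_m=\rho_m/b_m .
\end{equation}
The number $\rho_m$ will be, up to a bounded factor, the height of the
beams entering the $m$th peaks. From \eqref{2.23} and \eqref{2.24} we
obtain
\begin{equation}\label{2.25}
\rho_{m+1}=Kq^{\beta+k+1}\rho_m^2,\qquad
c_{m+1}=KA_k^-q^{k+1}c_m^2 .
\end{equation}

\begin{lem}\label{lem2.4}
\begin{enumerate}[(i)]
\item Let $\omega=M_k^-/(2KA_k^-q^{k+1})$. Then
\begin{equation}\label{2.26}
\int_\R\omega\,dh_k\le C,\qquad
\int_\R|\nabla_{\nu,h}\,\omega|\,dh_k\le Cq^{-k-1},
\end{equation}
and $\int_\R\omega\,dh_k=1+O(q)$ if $(h_{k+1},\dots,h_m)\in R_{m+1}$.
\item If $\e=(1,\dots,1)$, then $N_m^\e\ge b_m/2$ at the points where
$\nu=q^m$ and $h_j=q^j-q^m$ for $k\le j<m$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Each of the $2^{n-1}$ factors of $M_k^-$ is $g_k^+$ or $g_k^-$,
evaluated at $s+\sum_{j\in S,\,j>k}h_j$, where $s=\nu+h_k$. So
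\eqref{2.26} follows from \eqref{2.2}. On $R_{m+1}$ we have
$h_{k+1}=q^{k+1}+O(q^{k+2})$ and $h_j=O(q^{k+2})$ for $j\ge k+2$. Hence
\[
M_k^-=\bigl[g_k^{\e_{k+1}}(s)\,g_k^{-\e_{k+1}}(s+q^{k+1})
\bigr]^{2^{n-2}}+O(qA_k^-),
\]
and all terms vanish unless $|s-q^k|\le2q^{k+1}$. The expression in
brackets equals $g_k^+(s)^2$ if $\e_{k+1}=1$, and $g_k^+(s+q^{k+1})^2$
if $\e_{k+1}=-1$. Integrating in $s$ completes the proof of (i).

(ii) At these points $\Gamma_m^\e=q^{\beta m}$. A factor $a_S$ of
$H_m^\e$ with $\min S=j$ equals $g_j^+(q^j+O(q^{j+2}))$ if
$j+1\notin S$, and $g_j^-(q^j+q^{j+1}+O(q^{j+2}))$ if $j+1\in S$. In
both cases $a_S=q^{\beta j}(1+O(q))$. Hence $N_m^\e=b_m(1+O(q))$.
\end{proof}

Let $X=X[m,\e]$ be the space of bounded Lipschitz functions on
$\R^{n+1}$ with the norm
\[
\|w\|=\sup|w|+q^{m+2}\|\partial_\nu w\|_{L^\infty}
+\sum_{j\in J}q^{j+1}\|\partial_{h_j}w\|_{L^\infty}.
\]
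It is a Banach algebra. For $j\in J$ define
\[
(\I_j^\pm w)(x,t)=c_m\int_0^\infty(M_j^\mp w)(x-sv_j^\pm,t-s)\,ds .
\]

\begin{lem}\label{lem2.5}
The operators $\I_j^\pm$ are bounded on $X$, with
\begin{equation}\label{2.27}
\|\I_j^+\|\le Cc_mq^{j+1}A_j^-,\qquad
\|\I_j^-\|\le Cc_mq^{m+2}A_j^+ .
\end{equation}
Consequently
\begin{equation}\label{2.28}
\|\I_m^\pm\|\le C\theta,\qquad
\|\I_j^+\|\,\|\I_j^-\|\le C\theta\quad(j\in J).
\end{equation}
\end{lem}

\begin{proof}
If $S\ne\emptyset$ then $a_S$ depends only on $\nu$ and the $h_j$ with
$j\in S$. So \eqref{2.2} gives $\|a_S\|\le Cq^{\beta\min S}$. Let
$\mathbf e_j$ be the unit vector of the variable $h_j$. By \eqref{2.5},
\[
(\I_j^+w)(\nu,h)=\frac{c_m}2\int_0^\infty(M_j^-w)(\nu,h+r\mathbf e_j)\,dr .
\]
Here $\|M_j^-w\|\le CA_j^-\|w\|$. Because of the factor $a_{\{j\}}$,
the integrand and its derivatives vanish outside an $r$-interval of
length $4q^{j+1}$. This gives the first estimate in \eqref{2.27}.

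Next write $M_j^+=G(\nu)\widetilde M$, where $G(\nu)=a_\emptyset$. Then
\[
\|\widetilde M\|\le Cq^{-\beta(m+1)}A_j^+,\qquad
\int_\R G\,ds+q^{m+2}\sup G\le Cq^{\beta(m+1)+m+2},
\]
and by \eqref{2.5},
\[
(\I_j^-w)(\nu,h)=\frac{c_m}2\int_\nu^\infty
G(s)\,(\widetilde Mw)(s,h+(\nu-s)\mathbf e_j)\,ds .
\]
Derivatives in $h$ fall on $\widetilde Mw$. The derivative of the
integral in $\nu$ is the sum of $-G(\nu)(\widetilde Mw)(\nu,h)$ and the
same integral with $\partial_{h_j}(\widetilde Mw)$ in place of
$\widetilde Mw$. In particular $G$ is never differentiated. Since
$q^{m+2}\le q^{j+1}$, the second estimate in \eqref{2.27} follows.

Finally, \eqref{2.27}, \eqref{2.23}, and \eqref{2.24} give
\[
\|\I_m^+\|\le C\rho_mq^{m+1}\le Cq^{n-2-\beta},\qquad
\|\I_m^-\|\le C\rho_mq^{\beta+m+2}\le Cq^{n-1},
\]
and, since $j\ge m-n+1$,
\[
\|\I_j^+\|\,\|\I_j^-\|\le C\rho_m^2q^{\beta+m+j+3}\le Cq^{n-2-\beta}.
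\qedhere
\]
\end{proof}

\section{A single peak}\label{sec3}

In this section we solve \eqref{1.1} in one set $\Omega_m^\e$, when the
incoming beams are given, and we estimate the outgoing beam.

The incoming beams will be $c_mN_m^\eta\,U_m^\eta(y_m^\eta)$, where
$U_m=(U_m^\eta)_{\eta\in\Sigma}$ is a family of Lipschitz functions on
$Z_m$. Put
\[
d_{m,i}=q^{k+i}\max_{\eta\in\Sigma}\|\partial_iU_m^\eta\|_{L^\infty(Z_m)},
\qquad i=1,\dots,n .
\]
We call $U_m$ \emph{admissible} if $\frac12\le U_m^\eta\le2$ for all
$\eta$ and $d_{m,i}\le1$ for all $i$. The $i$th side of $Z_m^\pm$ has
length at most $8q^{k+i}$. Hence
\begin{equation}\label{3.1}
\operatorname*{osc}_{Z_m^\pm}U_m^\eta\le8\sum_{i=1}^nd_{m,i}.
\end{equation}

Let $U_m$ be admissible and fix $\e\in\Sigma$. Let $\pi^\pm$ be the
nearest point projections of $\R^n$ onto the boxes $Z_m^\pm$, and set
\[
U^+=U_m^\e(\pi^+y_m^\e),\qquad U^-=U_m^{\e'}(\pi^-y_m^{\e'}).
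\]
Then $\|U^\pm\|\le C$. By Lemma \ref{lem2.2}(i),
\begin{equation}\label{3.2}
M_m^+U^+=M_m^+\,U_m^\e(y_m^\e),\qquad
M_m^-U^-=M_m^-\,U_m^{\e'}(y_m^{\e'}).
\end{equation}

\begin{lem}\label{lem3.1}
There exist functions $p_j\in X$, $j\in J$, depending continuously on
$(U^+,U^-)\in X^2$, such that with
\begin{equation}\label{3.3}
w_j=\sum_{l\in J}p_l-np_j,\qquad
u_m^\pm=U^\pm+\I_m^\pm w_m,\qquad
u_j^\pm=\I_j^\pm w_j\quad(k\le j<m)
\end{equation}
we have
\begin{equation}\label{3.4}
p_j=u_j^+u_j^-\qquad\text{for all }j\in J .
\end{equation}
Moreover
\begin{equation}\label{3.5}
\|w_j\|\le C,\qquad\|u_m^\pm-U^\pm\|\le C\theta,\qquad
\|w_k-U^+U^-\|\le C\theta .
\end{equation}
\end{lem}

\begin{proof}
Let $\bar p_m=U^+U^-$ and $\bar p_j=0$ for $j<m$. Consider the map
$p\mapsto(u_j^+u_j^-)_{j\in J}$ defined by \eqref{3.3}, on the closed
unit ball of $X^n$ with center $\bar p$. By \eqref{2.28}, its values are
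within $C\theta$ of $\bar p$ and its Lipschitz constant is at most
$C\theta$. For small $q$ it is therefore a contraction of this ball.
Its fixed point depends continuously on $U^\pm$ and satisfies
$\|p-\bar p\|\le C\theta$. This and \eqref{2.28} give \eqref{3.5}.
\end{proof}

Define $U_{m+1}^\e$ on $Z_{m+1}$ by
\begin{equation}\label{3.6}
U_{m+1}^\e(h_{k+1},\dots,h_m,\nu)=\int_\R\omega\,w_k\,dh_k .
\end{equation}
By \eqref{2.5}, \eqref{2.6}, \eqref{2.7}, and \eqref{2.25},
\begin{equation}\label{3.7}
c_m^2\int_{-\infty}^\infty(Mw_k)(x-sv_k^+,t-s)\,ds
=c_{m+1}N_{m+1}^\e\,U_{m+1}^\e(y_{m+1}^\e).
\end{equation}
Thus the beam which leaves $\Omega_m^\e$ with velocity $v_k^+$ has the
form required of an incoming beam of the next generation. Carrying this
out for every $\e$ we obtain a family $U_{m+1}$, which depends
continuously on $U_m$ in the Lipschitz norms.

\begin{lem}\label{lem3.2}
If $U_m$ is admissible, then
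\begin{equation}\label{3.8}
d_{m+1,n}\le C\theta,\qquad
d_{m+1,i}\le C(d_{m,i+1}+\theta)\quad(1\le i<n).
\end{equation}
Also, for all $z\in Z_{m+1}$ and $z^\pm\in Z_m^\pm$,
\begin{equation}\label{3.9}
\bigl|U_{m+1}^\e(z)-U_m^\e(z^+)\,U_m^{\e'}(z^-)\bigr|
\le C\Bigl(\theta+\sum_{i=1}^nd_{m,i}\Bigr).
\end{equation}
\end{lem}

\begin{proof}
Estimate \eqref{3.9} follows from \eqref{3.6}, \eqref{3.5},
\eqref{3.1}, and Lemma \ref{lem2.4}(i).

For $i<n$ the $i$th variable of $U_{m+1}^\e$ is $h_{k+i}$, and its
weight in $d_{m+1,i}$ is $q^{k+i+1}$. The $n$th variable is $\nu$, with
weight $q^{m+2}$. These are the weights in the norm of $X$, and none of
them exceeds $q^{k+2}$. Differentiate \eqref{3.6} and multiply by the
weight. By \eqref{2.26}, the term in which $\omega$ is differentiated is
$O(q)$. By \eqref{3.5}, replacing $w_k$ with $U^+U^-$ in the other term
changes it by $O(\theta)$.

It remains to differentiate $U^+U^-$. If $i\le n-2$ then $h_{k+i}$ is
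the $(i+1)$st component of both $y_m^\e$ and $y_m^{\e'}$. If $i=n-1$
then $h_{k+i}=h_m$ occurs only in the $n$th component of $y_m^{\e'}$.
Hence
\[
q^{k+i+1}|\partial_{h_{k+i}}(U^+U^-)|\le4d_{m,i+1}\quad(1\le i<n),
\qquad q^{m+2}|\partial_\nu(U^+U^-)|\le4q\,d_{m,n}\le4q .
\]
This proves \eqref{3.8}.
\end{proof}

\section{The sequence of peaks}\label{sec4}

In this section we prove Theorems \ref{thm1.1} and \ref{thm1.2}. Let
$t_0=-q^{1-n}$. By Lemma \ref{lem2.2}(iii) all the sets $\Omega_m^\e$,
$m\ge0$, lie in $\{t_0<t<0\}$. For $\kappa\in\R$ and $v\in V$ put
\begin{equation}\label{4.1}
F_v=e^\kappa c_0\sum_{\e:\ \e_0e_0=v}N_0^\e .
\end{equation}
Then $F_v\ge0$ and $D_vF_v=0$, and $F_v=0$ unless $v=\pm e_n$. The
following theorem will imply Theorem \ref{thm1.1}.

\begin{thm}\label{thm4.1}
If $q$ is sufficiently small, then there exists
$\kappa\in[-\frac1{10},\frac1{10}]$ such that \eqref{1.1} has a
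solution $f$ in $\R^n\times[t_0,0)$ with $f(\cdot,t_0)=F(\cdot,t_0)$,
\begin{equation}\label{4.2}
\sup_{v\in V}\ \sup_{\R^n\times[t_0,0)}(|x|+|t|)\,|f_v(x,t)|<\infty,
\end{equation}
and
\begin{equation}\label{4.3}
\limsup_{(x,t)\to(0,0^-)}(|x|+|t|)\max_{v\in V}f_v(x,t)>0 .
\end{equation}
\end{thm}

\begin{proof}
We choose $\kappa$, define $f$, and then verify the equation and the
estimates.

\medskip
\noindent\textbf{Step 1. Choice of $\kappa$.}
Let $|\kappa|\le\frac1{10}$ and $U_0^\e\equiv e^\kappa$. Define
$U_1,U_2,\dots$ by \eqref{3.6} for as long as the preceding families
are admissible. We show that $\kappa$ can be chosen so that all of them
are admissible.

Suppose $U_0,\dots,U_m$ are admissible. The constants in the following
estimates do not depend on $m$. Since $d_{0,i}=0$, downward induction
on $i$ in \eqref{3.8} gives
\begin{equation}\label{4.4}
d_{l,i}\le C\theta\qquad\text{for }0\le l\le m+1,\ 1\le i\le n .
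\end{equation}
By \eqref{3.9} and \eqref{4.4}, for $l\le m+1$ the function $U_l^\e$ is
at least $\frac15$ and has oscillation $O(\theta)$ on $Z_l$. Let
$\lambda_l^\e$ be the value of $\log U_l^\e$ at the center of $Z_l$,
and let $L_l=2^{-n}\sum_\e\lambda_l^\e$. Using \eqref{3.9} again we get
\begin{equation}\label{4.5}
\lambda_{l+1}^\e=\lambda_l^\e+\lambda_l^{\sigma_l\e}+O(\theta)
\qquad\text{for }0\le l\le m .
\end{equation}
Averaging over $\e$ gives
\begin{equation}\label{4.6}
L_{m+1}=2L_m+O(\theta).
\end{equation}
Now iterate \eqref{4.5} at most $n$ times. Any $n$ consecutive
reflections $\sigma_l$ generate all changes of sign. Hence
\[
\lambda_{m+1}^\e=
\begin{cases}
2^{m+1}\kappa+O(\theta)&\text{if }m+1<n,\\
\sum_{\eta\in\Sigma}\lambda_{m+1-n}^\eta+O(\theta)&\text{if }m+1\ge n .
\end{cases}
\]
The main terms do not depend on $\e$, and so
\[
\log U_{m+1}^\e=L_{m+1}+O(\theta)\quad\text{on }Z_{m+1},
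\text{ for all }\e\in\Sigma .
\]
Together with \eqref{4.4} this shows that, for small $q$, the family
$U_{m+1}$ is admissible provided $|L_{m+1}|\le\frac1{10}$.

We now construct compact intervals $I_0\supset I_1\supset\cdots$ with
the following property: for $\kappa\in I_m$ the families
$U_0,\dots,U_m$ are admissible, and the continuous function
$\kappa\mapsto L_m$ maps $I_m$ onto $[-\frac1{10},\frac1{10}]$. Since
$L_0=\kappa$, we can take $I_0=[-\frac1{10},\frac1{10}]$. Given $I_m$,
the function $L_{m+1}$ is defined and continuous on $I_m$. By
\eqref{4.6} its range contains $[-\frac1{10},\frac1{10}]$. Hence it
maps some compact subinterval $I_{m+1}$ onto
$[-\frac1{10},\frac1{10}]$, and this subinterval has the required
property. We fix $\kappa\in\bigcap_mI_m$.

\medskip
\noindent\textbf{Step 2. Definition of $f$.}
Lemma \ref{lem3.1} now applies to every pair $(m,\e)$ with $m\ge0$. For
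$v=v_j^\pm$ set
\begin{equation}\label{4.7}
\phi_v[m,\e](x,t)=c_m^2\int_0^\infty(Mw_j)(x-sv,t-s)\,ds
=c_m\bigl(M_j^\pm\,\I_j^\pm w_j\bigr)(x,t),
\end{equation}
where the second equality follows from \eqref{2.6}. This function
vanishes at $(x,t)$ unless the backward characteristic from $(x,t)$
with velocity $v$ meets $\Omega_m^\e$. Define
\begin{equation}\label{4.8}
f_v=F_v+\sum_{m\ge0}\sum_{\e\in\Sigma}\phi_v[m,\e]
\qquad\text{in }\R^n\times[t_0,0).
\end{equation}
By Lemma \ref{lem2.2}(iii), on each compact subinterval of $[t_0,0)$
only finitely many terms are nonzero. So $f$ is continuous and bounded
there, and $f(\cdot,t_0)=F(\cdot,t_0)$.

For any integer $i$, let $w_{(i)}$ and $p_{(i)}$ denote the functions
$w_j$ and $p_j$ of a given peak, where $j\in J$ and $j\equiv i\pmod n$.
Then, along characteristics,
\[
D_vf_v=\sum_{m,\e}c_m^2\,(Mw_{(i)})[m,\e]\qquad\text{for }v=\pm e_i .
\]
In view of the definition of $w_j$ in \eqref{3.3}, $f$ solves
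\eqref{1.1} provided
\begin{equation}\label{4.9}
f_{e_i}f_{-e_i}=\sum_{m,\e}c_m^2\,(Mp_{(i)})[m,\e]
\qquad\text{for }i=1,\dots,n .
\end{equation}

\medskip
\noindent\textbf{Step 3. Proof of \eqref{4.9}.}
We verify \eqref{4.9} on each $i$-plane $\Pi$. Only the peaks whose
sets $\Omega_m^\e$ meet $\Pi$ contribute to either side. There are two
cases, according to Lemma \ref{lem2.3}.

\smallskip
\noindent\textbf{Case I.} Suppose (a) holds. Then $F_{\pm e_i}=0$ on
$\Pi$. If $\Pi$ meets no set $\Omega_m^\e$, both sides of \eqref{4.9}
vanish. Otherwise it meets exactly one. Let $j\in J$ be congruent to
$i$. Then $j\ne m$, since otherwise $N_m^\e$ would vanish on $\Pi$ by
(a) but not at the points of $\Pi\cap\Omega_m^\e$ where $M\ne0$, or
else $M=0$ on $\Pi$ and both sides of \eqref{4.9} vanish. By
\eqref{4.7} and \eqref{3.3}, $f_{v_j^\pm}=c_mM_j^\pm u_j^\pm$ on $\Pi$.
By \eqref{2.6} and \eqref{3.4} the product of these two functions is
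$c_m^2Mp_j$, as required.

\smallskip
\noindent\textbf{Case II.} Suppose (b) holds for the pair $(m,\e)$. Let
$v=\e_me_m$, and use $\nu=\psi_\e$ and $\nu'=\psi_{\e'}$ as coordinates
on $\Pi$. Along a backward characteristic with velocity $v$, $\nu$ is
constant and $\nu'$ increases. For velocity $-v$ their roles are
exchanged. By Lemma \ref{lem2.2}(ii) and \eqref{2.4},
\begin{equation}\label{4.10}
\begin{gathered}
\Omega_m^\e\cup\Omega_m^{\e'}\subset\{\nu\le2q^m,\ \nu'\le2q^m\},\\
\Omega_{m-1}^\e\subset\{\nu\le2q^m<\nu'\},\qquad
\Omega_{m-1}^{\e'}\subset\{\nu'\le2q^m<\nu\}.
\end{gathered}
\end{equation}

Consider first a point of $\Pi$ with $\nu'>2q^m$. The two backward
characteristics from it can meet only $\Omega_{m-1}^\e$. If $m\ge1$
then $F_{\pm v}=0$ on $\Pi$, and \eqref{4.9} follows at this point as
in Case I, with the peak $(m-1,\e)$ and $j=m-n$. If $m=0$ then
$f_{-v}=e^\kappa c_0N_0^{\e'}=0$ at this point, and both sides of
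\eqref{4.9} vanish. Points with $\nu>2q^m$ are treated in the same way,
with $\e$ and $\e'$ exchanged.

Now consider a point of $\Pi$ with $\nu,\nu'\le2q^m$, and suppose
$m\ge1$. By \eqref{4.10}, the characteristic line with velocity $v$
through this point misses $\Omega_{m-1}^{\e'}$, and its intersection
with $\Omega_{m-1}^\e$ lies entirely in the past. Hence \eqref{3.7}
shows that the peaks of generation $m-1$ contribute
$c_mN_m^\e U_m^\e(y_m^\e)$ to $f_v$. If $m=0$, the same expression is
the contribution of $F_v$. We split it by means of \eqref{2.7} and
\eqref{3.2}, and add the contributions \eqref{4.7} of the peaks
$(m,\e)$ and $(m,\e')$. The result is
\begin{equation}\label{4.11}
f_v=c_m(M_m^+u_m^+)[m,\e]+c_m(M_m^-u_m^-)[m,\e'].
\end{equation}
Exchanging $\e$ and $\e'$ gives
\[
f_{-v}=c_m(M_m^+u_m^+)[m,\e']+c_m(M_m^-u_m^-)[m,\e].
\]
When we multiply these expressions, two of the four terms vanish by
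\eqref{2.8}. By \eqref{2.6} and \eqref{3.4} the other two give
\[
f_vf_{-v}=c_m^2(Mp_m)[m,\e]+c_m^2(Mp_m)[m,\e'].
\]
By \eqref{4.10} this is the right side of \eqref{4.9}. Thus $f$ solves
\eqref{1.1}.

\medskip
\noindent\textbf{Step 4. Proof of \eqref{4.2} and \eqref{4.3}.}
By \eqref{4.7}, \eqref{2.27}, \eqref{3.5}, \eqref{2.23}, and
\eqref{2.25},
\[
|\phi_v[m,\e]|\le Cc_m^2A_j^+A_j^-q^{k+1}
=Cq^{\beta+k+1}\rho_m^2\le C\rho_{m+1}.
\]
By Lemma \ref{lem2.2}(iii), $\phi_v[m,\e]$ vanishes at a point with
$t<0$ unless $|x|+|t|\le3q^k$. The numbers $\rho_m$ form an increasing
geometric sequence, and $\rho_{m+1}q^k$ does not depend on $m$. So the
sum in \eqref{4.8} is bounded by a constant, depending on $q$, times
$(|x|+|t|)^{-1}$. The functions $F_v$ are bounded, and by Lemma
\ref{lem2.2}(i) and \eqref{2.4} they have bounded support in
$\R^n\times[t_0,0]$. This proves \eqref{4.2}.

Next let $\e=(1,\dots,1)$ and $m\ge1$. Let $(x^m,t^m)$ be the point
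with
\[
\nu=q^m,\qquad h_m=q^m,\qquad h_j=q^j-q^m\quad(k\le j<m).
\]
Then $(x^m,t^m)\to(0,0)$ and $-t^m\ge q^k/4$. By Lemma
\ref{lem2.4}(ii), $N_m^\e\ge b_m/2$ at this point. The point therefore
falls under Case II, with $\nu=q^m$ and $\nu'=2q^m$, and \eqref{4.11}
holds there. By \eqref{3.5} and admissibility, $u_m^\pm\ge\frac14$ for
every peak. Hence \eqref{4.11} and \eqref{2.7} give
\[
f_{e_m}(x^m,t^m)\ge\tfrac14c_mN_m^\e(x^m,t^m)\ge\tfrac18\rho_m .
\]
Since $\rho_mq^k$ is a positive number independent of $m$, we obtain
\eqref{4.3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}]
Let $f$ be given by Theorem \ref{thm4.1}. Its data $F(\cdot,t_0)$ are
nonnegative and compactly supported. Each $N_0^\e$ is the product of
the $C^\infty$ function $H_0^\e$ and $G(\psi_\e)$, where
$G=\sum_{j\ge0}g_j^{\e_{j+1}}$. The function $G$ has compact support,
is $C^\infty$ on $\R\setminus\{0\}$, and satisfies
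\[
|G^{(l)}(s)|\le C(l,q)\,|s|^{\beta-l}\qquad\text{for }s\ne0,\ l=0,1,2,\dots
\]
As $\beta$ is not an integer, it follows that $G\in C^\beta(\R)$. Thus
$F(\cdot,t_0)$ belongs to $C^\beta(\R^n)$ and is $C^\infty$ outside the
hyperplanes $\{\e\cdot x=t_0\}$, $\e\in\Sigma$.

Let $\lambda=|t_0|/T$. By Remark \ref{rem1}, the function
$\lambda f(\lambda x,t_0+\lambda t)$ solves \eqref{1.1} on $[0,T)$. By
Theorem \ref{thmA} it is nonnegative and is the only solution with its
data. Estimates \eqref{4.2} and \eqref{4.3} become \eqref{1.4} and
\eqref{1.5}, and \eqref{1.5} shows that $T^*=T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.2}]
Let $f$ be the solution in Theorem \ref{thm1.1}. Mollifying $f^0$ gives
a sequence of nonnegative $C^\infty$ data which is bounded in
$C^\beta$, is supported in a fixed ball, and converges uniformly to
$f^0$. Suppose that along a subsequence the corresponding solutions
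satisfy $\|f^{(l)}(t)\|_\infty\le A$ for $t<\min\{T,T_l^*\}$. By
Theorem \ref{thmA}, $T_l^*>T$ and $f^{(l)}(t)\to f(t)$ uniformly for
each $t<T$. Hence $\|f(t)\|_\infty\le A$ for all $t<T$, which
contradicts \eqref{1.5}.
\end{proof}

\appendix
\section{Local existence}\label{secA}

The following facts are standard (see, e.g., \cite{PI}). We include
the short proof.

\begin{thm}\label{thmA}
For bounded continuous data $f^0$, \eqref{1.1} has a unique solution on
a maximal interval $[0,T^*)$. If $T^*<\infty$ then
\[
\|f(t)\|_\infty\ge\frac1{2n(T^*-t)}\qquad\text{for }0\le t<T^* .
\]
If $f^0\ge0$ then $f\ge0$. If $f^0$ has bounded continuous derivatives
up to order $r$, then $f$ is of class $C^r$. Two solutions $f$ and
$\tilde f$ which are bounded by $A$ on $[0,t]$ satisfy
\[
\|f(t)-\tilde f(t)\|_\infty\le e^{4nAt}\|f(0)-\tilde f(0)\|_\infty .
\]
\end{thm}

\begin{proof}
On the set $\max_v|f_v|\le A$ the right side of \eqref{1.1} is bounded
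by $2nA^2$ and has Lipschitz constant at most $4nA$. Existence,
uniqueness, and the last estimate follow from Picard iteration along
characteristics and Gronwall's inequality. Comparison with $y'=2ny^2$
gives the lower bound. The derivatives of $f$ satisfy linear equations
whose coefficients are bounded as long as $f$ is, which gives the
regularity. Finally, write \eqref{1.1} as
\[
D_vf_v+\Lambda f_v=\sum_{i:\ e_i\ne\pm v}f_{e_i}f_{-e_i}
+\bigl(\Lambda-(n-1)f_{-v}\bigr)f_v .
\]
For large $\Lambda$, the Picard iteration for this form preserves
nonnegativity on a short time interval. Repeating this argument gives
$f\ge0$ on $[0,T^*)$.
\end{proof}

\end{document}
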